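\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sC}{{}^*\mathbb{C}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\St}{\mathcal{S}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rank}{rank}

\title{Functional transcendence of the Riemann zeta function and other $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Ax--Lindemann--Weierstrass theorem with derivatives for the Riemann zeta function $\zeta$ and all cuspidal automorphic $L$-functions over $\QQ$. It holds over the field generated by the exponential and Gamma functions at algebraic arguments. For holomorphic arguments, we prove the Ax--Schanuel inequality when there are two arguments, and for any number of arguments that tend to infinity in a horizontal strip. As applications, we determine the bialgebraic varieties and the atypical hypersurfaces of $\zeta$.
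\end{abstract}

\maketitle

\section{Introduction}

Functional transcendence asks which algebraic relations can hold among holomorphic functions $f_1,\dots,f_n$ and their images under a given special function. The model is the theorem of Ax \cite{Ax} on the exponential function, which traces every unexpected relation back to a linear relation among the $f_j$. Results of this shape are called Ax--Schanuel theorems, or Ax--Lindemann--Weierstrass theorems when the $f_j$ are algebraic. They are known for the modular $j$ function (Pila and Tsimerman \cite{PT}) and for many other uniformizing maps (see Bl\'azquez-Sanz et al.\ \cite{BCFN}). Together with the counting theorem of Pila and Wilkie \cite{PW}, they underlie the Diophantine applications of o-minimality.

All these functions satisfy algebraic differential equations. The functions $\Gamma$ and $\zeta$ satisfy none, by theorems of H\"older and Hilbert (see Ostrowski \cite{Ost}). They are nevertheless o-minimal on real half-lines (Van den Dries and Speissegger \cite{DS}) and on certain unbounded complex domains (Padgett and Speissegger \cite{PS}), and one would like transcendence theorems to go with this. For $\Gamma$, Eterovi\'c and Padgett \cite{EP} proposed an Ax--Schanuel conjecture, Eterovi\'c et al.\ \cite{EPZ} classified the bialgebraic varieties, and Di Vizio and Pellarin \cite{DP} proved the differential independence of a large class of shifts. The last two papers use the difference equation of $\Gamma$.

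There is no such equation for $\zeta$, and the published results known to us concern special arguments. Shifts were studied by Ostrowski \cite{Ost}, Reich \cite{Reich}, and Chiang and Feng \cite{CF}. Independence of Dirichlet $L$-functions follows from their value distribution (Voronin \cite{Vor}), a method that also reaches certain nonlinear shifts (Pa\'nkowski \cite{Pan2}). Formal Dirichlet series were treated by Shapiro and Sparer \cite{SS} and by Pong \cite{Pong}. Markus \cite{Mar} conjectured that $\zeta$ and $\Gamma$ are differentially independent; see Han and Liu \cite{HL} for partial results.

Our first theorem allows arbitrary algebraic arguments. Let $\F$ be the family of standard $L$-functions of the cuspidal automorphic representations of $\mathrm{GL}_d$ over $\QQ$, for all $d\ge1$, with central character trivial on the positive reals. It contains $\zeta$ and the primitive Dirichlet $L$-functions. The functional equation of $L\in\F$ links $L(s)$ to $\widetilde L(1-s)$, where $\widetilde L(s):=\overline{L(\bar s)}$ is again in $\F$. We call pairs $(L_1,f_1),\dots,(L_n,f_n)$ \textbf{unrelated} if, for $i\ne j$, the pair $(L_i,f_i)$ is neither $(L_j,f_j)$ nor $(\widetilde L_j,1-f_j)$. For an irreducible complex variety $X$, let $\K_X$ be the field generated by $\CC(X)$ and all functions $e^g$ and $\Gamma^{(k)}(g)$, with $g\in\CC(X)$ nonconstant and $k\ge0$.

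\begin{theorem}\label{alw}
Let $L_1,\dots,L_n\in\F$, and let $f_1,\dots,f_n\in\CC(X)$ be nonconstant. The functions
\[
L_j^{(k)}(f_j),\qquad 1\le j\le n,\quad k\ge0,
\]
are algebraically independent over $\K_X$ if and only if the pairs $(L_j,f_j)$ are unrelated.
\end{theorem}

Any finitely many algebraic functions are rational on a suitable $X$. So the theorem applies, for instance, to $\zeta(z)$, $\zeta(iz)$, $\zeta(\pi z)$, $\zeta(z+1/z)$ and $\zeta(\sqrt z)$ together. The case $n=1$ contains the statement conjectured by Markus. Some hypothesis about reflections is needed even over $\CC(X)$, since
\[
4\pi^2\zeta(s)\zeta(-1-s)=-s(s+1)\zeta(1-s)\zeta(s+2).
\]

Now let $f_1,\dots,f_n$ be nonconstant holomorphic functions on a connected complex manifold $Z$, and let $\rank(f)$ be the generic rank of their Jacobian matrix. We write $\td$ for transcendence degree and set
\[
\td_N:=\td_{\CC}\CC\big(f_j,\,L_j^{(k)}(f_j):\ 1\le j\le n,\ 0\le k\le N\big).
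\]
The \textbf{Ax--Schanuel inequality} is the assertion that
\begin{equation}\label{as}
\td_N\ge n(N+1)+\rank(f)\qquad\text{for all }N\ge0 .
\end{equation}

\begin{theorem}\label{asthm}
Assume that the pairs $(L_j,f_j)$ are unrelated. Then \eqref{as} holds in each of the following cases:
\begin{enumerate}
\item $n=2$;
\item $n$ is arbitrary, and there is a sequence in $Z$ along which $|\Re f_j|\to\infty$ and $\Im f_j$ is bounded, for every $j$.
\end{enumerate}
\end{theorem}

Part (1) makes no assumption on the growth or the analytic continuation of $f_1$ and $f_2$. We expect \eqref{as} to hold for all unrelated pairs, but we do not prove this for $n\ge3$. Our method needs points at infinity at which no argument is high up near the critical strip, and for general holomorphic arguments we can find such points only when $n=2$.

Both theorems come from a statement about a single nonstandard point, Theorem \ref{point} below. Its proof attaches a derivation to each prime and lets the prime grow. The use of large primes goes back to Ostrowski \cite{Ost}, derivations indexed by primes appear in \cite{SS}, and Pa\'nkowski \cite{Pan1} used the six exponentials theorem to separate dilations of $\zeta$. The role of o-minimality is this: by the definability of the complex Stirling function \cite{PS}, all the auxiliary quantities lie in a field whose value group has finite rank. Such a field can interfere with only finitely many primes.

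Section \ref{rank_sec} constructs these fields and the derivations, and Section \ref{point_sec} proves Theorem \ref{point}. In Section \ref{alg_sec} we prove Theorem \ref{alw} and apply it to bialgebraic varieties and rational points. Section \ref{hol_sec} reduces \eqref{as} to an asymptotic bound and proves Theorem \ref{asthm}(2). Section \ref{two_sec} proves Theorem \ref{asthm}(1) and describes the atypical hypersurfaces of $\zeta$.

\section{Fields of finite rank}\label{rank_sec}

We fix a nonprincipal ultrafilter on $\NN$, with ultrapowers $\sR$ and $\sC$. A sequence in a set $Z$ defines a point $\xi\in{}^*Z$, at which functions on $Z$ can be evaluated. An element of $\sC$ is \textbf{finite} if its modulus is bounded by a real number, and \textbf{infinite} otherwise. A finite $x$ has a standard part $\st x\in\CC$.

Let $G$ be the quotient of $(\sR,+)$ by the finite elements, and write $[x]\in G$ for the class of $x$. Then $G$ is an ordered $\RR$-vector space, and $v(x):=[-\log|x|]$ is a valuation on $\sC$ with residue field $\CC$. In particular,
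\begin{equation}\label{val}
v(m^{-s})=[\Re s]\log m\qquad\text{for integers }m\ge1\text{ and }s\in\sC .
\end{equation}
For elements of a valued field, $x=O(y)$ means $v(x)\ge v(y)$, and $x=o(y)$ means $v(x)>v(y)$.

All subfields of $\sC$ considered below contain $\CC$. The \textbf{rank} of such a field $E$ is the dimension of the $\QQ$-span of $v(E^\times)$. Adjoining one element raises the rank by at most one.

We use the structure $\RR_\G$ generated by multisummable series, which expands $\RR_{\mathrm{an}}$. The Stirling function is $\varphi(z):=\log\Gamma(z)-(z-\frac12)\log z+z-\frac12\log2\pi$.

\begin{fact}\label{omin}
\begin{enumerate}
\item $\RR_\G$ is o-minimal and polynomially bounded, with field of exponents $\QQ$ \cite{DS}.
\item For $\alpha<\frac\pi2$, the restriction of $\varphi$ to $\{|z|>1,\ |\arg z|<\alpha\}$ is definable in $\RR_\G$ \cite[Section 5]{PS}.
\item If $M\subseteq\sR$ is the definable closure, in the sense of $\RR_\G$, of $\RR$ and $r$ further elements, then the $\QQ$-span of $v(M^\times)$ has dimension at most $r$. This is the Wilkie inequality \cite[Section 5]{vdD}.
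\end{enumerate}
\end{fact}

Let $\psi:=\Gamma'/\Gamma$. We denote by $\St$ the $\CC$-algebra generated by the functions $\psi^{(k)}(\lambda z+\mu)$ with $k\ge1$, $\lambda>0$ and $\mu\in\CC$. A subfield $E\subseteq\sC$ is a \textbf{$\G$-field} if it has finite rank and the following two properties:
\begin{itemize}
\item $h(u)\in E$ whenever $u\in E$ is finite, $h$ is meromorphic near $\st u$, and $u$ is not a pole of $h$;
\item $h(z)\in E$ whenever $h\in\St$ and $z\in E$ is infinite, with $\Re z>0$ and $\Im z=O(\Re z)$.
\end{itemize}

\begin{lemma}\label{gfield}
\begin{enumerate}
\item Every finite subset of $\sC$ is contained in a $\G$-field.
\item For each nonzero $h\in\St$ there are $e\in\NN$ and $c\in\CC^\times$ such that $h(z)=z^{-e}(c+O(1/z))$ as $z\to\infty$ with $\Re z\ge0$. Hence, for infinite $z\in\sC$ with $\Re z\ge0$, the values $h(z)$, $h\in\St$, generate a field of rank at most one.
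\end{enumerate}
\end{lemma}

\begin{proof}
We have $\psi'(z)=z^{-1}+\frac12z^{-2}+\varphi''(z)$, and derivatives of definable functions are definable. So by Fact \ref{omin}(2), each $h\in\St$ is definable for large $|z|$ in each sector $|\arg z|<\alpha<\frac\pi2$.

For (1), let $M$ be the definable closure of the real and imaginary parts of the given elements, and take $E:=M[i]$. Since $|x|\in M$ for $x\in E$, the rank of $E$ is finite by Fact \ref{omin}(3). A meromorphic germ is definable on a small disc, so both properties hold.

For (2), Stirling's series gives $h$ an asymptotic expansion in powers of $1/z$, valid uniformly for $\Re z\ge0$. If this expansion is zero, then the definable function $|h(x)|$ decays faster than every power as $x\to+\infty$. By polynomial boundedness it vanishes for large $x$, so $h=0$.
\end{proof}

\begin{lemma}\label{deriv}
Let $E\subseteq\sC$ be a subfield, and let $(x_\beta)$ be a family in $\sC^\times$ whose valuations are $\QQ$-linearly independent modulo the $\QQ$-span of $v(E^\times)$. There is a valued field $\HH\supseteq\sC$, with value group $G$ and residue field $\CC$, that has the following property. For any complex numbers $\phi_\beta$, there is a derivation $D$ of $\HH$ such that
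\[
D|_E=0,\qquad Dx_\beta=\phi_\beta x_\beta,\qquad Dx=O(x)\quad\text{for all }x\in\HH .
\]
\end{lemma}

\begin{proof}
We use Kaplansky's embedding theorem in the following form (see Poonen \cite[Theorem 2]{Poo}). Let $H$ be a divisible ordered group, and let $F\subseteq F'$ be valued fields containing $\CC$, with residue field $\CC$ and values in $H$. Then every value-preserving $\CC$-embedding of $F$ in the Hahn field $\CC((\varpi^H))$ extends to $F'$.

Let $G_0$ be the $\QQ$-span of $v(E^\times)$, and embed $E$ in $\CC((\varpi^{G_0}))$. The terms of a polynomial in the $x_\beta$ over $E$ have distinct valuations. So $x_\beta\mapsto\varpi^{v(x_\beta)}$ extends this to a value-preserving embedding of $E(x_\beta)$ in $\HH:=\CC((\varpi^G))$, which we extend further to $\sC$. Choose an additive map $\phi:G\to\CC$ with $\phi|_{G_0}=0$ and $\phi(v(x_\beta))=\phi_\beta$, and set $D(\sum c_\gamma\varpi^\gamma):=\sum\phi(\gamma)c_\gamma\varpi^\gamma$.
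\end{proof}

\section{Independence at infinite points}\label{point_sec}

We use only three properties of $\F$.

\begin{enumerate}[(L1)]
\item Each $L\in\F$ is a quotient of entire functions of finite order. For $\Re s>1$,
\[
\Lambda_L(s):=-\frac{L'(s)}{L(s)}=\sum_m b_L(m)m^{-s}
\]
converges absolutely, and $b_L$ is supported on the prime powers. For primes $p$ we write $b_L(p)=a_L(p)\log p$.
\item We have $\widetilde L\in\F$, and there are $\eta\in\CC^\times$, $Q>0$, $\lambda_i>0$ and $\mu_i\in\CC$ such that
\[
L(s)=\eta\, Q^s\prod_i\frac{\Gamma(\lambda_i(1-s)+\bar\mu_i)}{\Gamma(\lambda_is+\mu_i)}\cdot\widetilde L(1-s).
\]
\item For $L_1,L_2\in\F$ and $t\in\RR$, as $\sigma\to1^+$,
\[
\sum_p\frac{a_{L_1}(p)\overline{a_{L_2}(p)}}{p^{\sigma+it}}=
\begin{cases}\log\frac1{\sigma-1}+O(1)&\text{if }L_1=L_2\text{ and }t=0,\\ O(1)&\text{otherwise.}\end{cases}
\]
\end{enumerate}

The first two are standard \cite[Chapter 5]{IK}. The third is Selberg orthogonality. It follows from the location of the poles of Rankin--Selberg $L$-functions and their nonvanishing on $\Re s=1$ (Shahidi \cite{Sha}), because the higher prime powers contribute $O(1)$ by Jiang \cite[Theorem 1.2]{Jiang}. For Dirichlet $L$-functions, (L3) is classical. The $L$-functions of irreducible Artin representations over $\QQ$ also satisfy (L1)--(L3), so our results hold for that family too.

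Apply the reflection formula to the denominators in (L2) and take logarithmic derivatives. This gives
\begin{equation}\label{fe}
\Lambda_L(1-z)+\Lambda_{\widetilde L}(z)=\Psi_L(z)+T_L(z),
\end{equation}
where $\Psi_L$ is a linear combination of functions $\psi(\lambda z+\mu)$ with $\lambda>0$, and $T_L$ is a constant plus a linear combination of functions $\cot(\lambda z+\mu)$. Note that $\Psi_L^{(k)}\in\St$ for $k\ge1$, and that every derivative of $T_L$ is a polynomial in the same finitely many cotangents.

\begin{theorem}\label{point}
Let $(L_1,s_1),\dots,(L_n,s_n)\in\F\times\sC$ be unrelated pairs with every $\Re s_j$ infinite. Let $E\subseteq\sC$ have finite rank, and assume the following.
\begin{enumerate}[(a)]
\item If an integer linear combination $u$ of the $s_j$ has finite real part, then $u$ is finite, and $E$ contains $u$ and $m^u$ for all integers $m\ge1$.
\item If $\Re s_j<0$, then $E$ contains $h(1-s_j)$ for all $h\in\St$, and $1-s_j$ is not a pole of any of the cotangents in $T_{L_j}$.
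\end{enumerate}
Then there is a constant $C$ such that, for all $N$,
\[
\td_E E\big(L_j^{(k)}(s_j):\ 1\le j\le n,\ k\le N\big)\ge nN-C .
\]
\end{theorem}

The proof has two arithmetic inputs. The first is an extension of the six exponentials theorem, due to Waldschmidt \cite{Wal} and Emsalem \cite{Ems}; see also \cite[Chapter 11]{WalBook}.

\begin{fact}\label{six}
Let $W\subseteq\CC^r$ be a linear subspace with $W\cap\QQ^r=\{0\}$. Then the points of $W$ whose coordinates are logarithms of algebraic numbers form a finite-dimensional $\QQ$-vector space.
\end{fact}

\begin{lemma}\label{primes}
The sequences $a_L(p)(\log p)^kp^{-w}$, for distinct triples $(L,w,k)\in\F\times\CC\times\NN$, are linearly independent over $\CC$ on every cofinite set of primes.
\end{lemma}

\begin{proof}
Suppose that $\sum_\alpha\gamma_\alpha a_{L_\alpha}(p)(\log p)^{k_\alpha}p^{-w_\alpha}=0$ for all large $p$, with all $\gamma_\alpha\ne0$. Among the indices with $\Re w_\alpha$ minimal, let $A$ consist of those with $k_\alpha$ maximal. Then
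\[
\Big|\sum_{\alpha\in A}\gamma_\alpha a_{L_\alpha}(p)p^{-i\Im w_\alpha}\Big|^2=O\Big(\frac1{(\log p)^2}\sum_\alpha|a_{L_\alpha}(p)|^2\Big),
\]
and the pairs $(L_\alpha,\Im w_\alpha)$ with $\alpha\in A$ are distinct. Multiply by $p^{-\sigma}$ and sum over $p$. By (L3), the left side becomes $\sum_{\alpha\in A}|\gamma_\alpha|^2\log\frac1{\sigma-1}+O(1)$ and the right side becomes $o(\log\frac1{\sigma-1})$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Write $\Lambda_j:=\Lambda_{L_j}$. It suffices to bound from below the transcendence degree over $E$ of the $\Lambda_j^{(k)}(s_j)$ with $k<N$, and for this we may enlarge $E$ by finitely many elements. If $\Re s_j<0$, we adjoin $\Psi_{L_j}(1-s_j)$ and the values at $1-s_j$ of the cotangents in $T_{L_j}$. By \eqref{fe} and (b), we may then replace $(L_j,s_j)$ by $(\widetilde L_j,1-s_j)$. So we assume that every $\Re s_j$ is positive and that the pairs $(L_j,s_j)$ are distinct.

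\smallskip
\emph{Step 1: the derivations.} Put $\sigma_j:=[\Re s_j]>0$. Let $\tau_1,\dots,\tau_r$ be a basis of the free abelian group generated by the $\sigma_j$, and choose integer combinations $z_i$ of the $s_j$ with $[\Re z_i]=\tau_i$. Then
\[
s_j=u_j+\sum_i n_{ji}z_i,
\]
where $n_{ji}\in\ZZ$ and $\Re u_j$ is finite. By (a), $m^{-u_j}\in E$ for all $m$.

For primes $q$, put $x_{q,i}:=q^{-z_i}$, so that $v(x_{q,i})=\tau_i\log q$. A rational relation $\sum_{q,i} e_{q,i}v(x_{q,i})=0$ determines, and is determined by, the point $(\sum_qe_{q,i}\log q)_i$ of
\[
W:=\Big\{\ell\in\RR^r:\ \sum_i\ell_i\tau_i=0\Big\}.
\]
The complexification of $W$ has no nonzero rational point. By Fact \ref{six}, these relations form a finite-dimensional space. Since $E$ has finite rank, so do the relations modulo the $\QQ$-span of $v(E^\times)$. Hence there is a finite set $S$ of primes such that Lemma \ref{deriv} applies to the $x_{q,i}$ with $q\notin S$. The numbers $r$ and $|S|$ do not depend on $N$.

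Choose $\phi_1,\dots,\phi_r\in\CC$ such that $\omega_j:=\sum_in_{ji}\phi_i\neq0$ for every $j$. For each prime $p\notin S$, we obtain a derivation $D_p$ of $\HH$ that vanishes on $E$, satisfies $D_px=O(x)$ for all $x$, and has
\[
D_px_{p,i}=\phi_ix_{p,i},\qquad D_px_{q,i}=0\quad\text{for }q\notin S\cup\{p\}.
\]

\smallskip
\emph{Step 2: divided differences.} Group the indices into \textbf{blocks}, putting $j$ and $j'$ together if $L_j=L_{j'}$ and $s_j-s_{j'}$ is infinitesimal. In each block $B$ fix an index $j_B$. List the differences $s_j-s_{j_B}$ for $j\in B$, each repeated $N$ times, as $\epsilon_0,\dots,\epsilon_{|B|N-1}$.

Let $\alpha=(B,k)$ with $0\le k<|B|N$; there are $nN$ such indices. We write $k_\alpha:=k$, and we let $L_\alpha$, $s_\alpha$, $\sigma_\alpha$, $\omega_\alpha$ and $n_{\alpha i}$ refer to the index $j_B$. Let $Y_\alpha$ be the divided difference of $\epsilon\mapsto\Lambda_{L_\alpha}(s_\alpha+\epsilon)$ at the nodes $\epsilon_0,\dots,\epsilon_k$. The nodes lie in $E$ by (a), and distinct indices in $B$ give distinct nodes. So $Y_\alpha$ is an $E$-linear combination of the $\Lambda_j^{(l)}(s_j)$ with $l<N$.

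Taking divided differences term by term, we get
\[
Y_\alpha=\sum_m\beta_\alpha(m)m^{-s_\alpha},\qquad \beta_\alpha(m):=b_{L_\alpha}(m)\rho_\alpha(m),
\]
where $\rho_\alpha(m)$ is the divided difference of $\epsilon\mapsto m^{-\epsilon}$. By the Hermite--Genocchi formula, $\rho_\alpha(m)$ is $(-\log m)^k/k!$ times an average of $m^{-\epsilon}$ over the convex hull of the nodes. In particular, $|\rho_\alpha(m)|\le m(\log m)^k$ for all $m\in{}^*\NN$. By (L1), it follows for each standard $M\ge1$ that
\begin{equation}\label{tail}
\sum_{m\ge M}(\log m)\,|\beta_\alpha(m)m^{-s_\alpha}|=O(M^{-s_\alpha}).
\end{equation}
For standard $m$, the element $\beta_\alpha(m)$ is finite and lies in $E$, by (a). For standard primes $p$,
\begin{equation}\label{stpart}
\st\beta_\alpha(p)=\frac{(-1)^{k_\alpha}}{k_\alpha!}\,a_{L_\alpha}(p)(\log p)^{k_\alpha+1}.
\end{equation}

\smallskip
\emph{Step 3: differentiating the series.} For $q\in S$ and $1\le i\le r$, define a vector $V_{q,i}\in(\sC)^{nN}$ by
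\[
V_{q,i,\alpha}:=n_{\alpha i}\sum_{\nu\ge1}\nu\,\beta_\alpha(q^\nu)q^{-\nu s_\alpha}.
\]
Let $p\notin S$, and put $\kappa_{q,i}:=D_px_{q,i}/x_{q,i}=O(1)$. For a standard prime power $m=q^\nu$, we have
\[
D_p(m^{-s_\alpha})=\nu\, m^{-s_\alpha}\sum_in_{\alpha i}\kappa_{q,i}.
\]
We apply this to the terms of $Y_\alpha$ with $m\le p$. Only $m=p$ and the powers of primes in $S$ contribute. By \eqref{tail}, the remainder of $Y_\alpha$ is $O((p+1)^{-s_\alpha})$, hence so is its image under $D_p$. The same bound holds for the part of $V_{q,i,\alpha}$ with $q^\nu>p$. As $\Re s_\alpha$ is infinite, we conclude that
\begin{equation}\label{Dp}
D_pY_\alpha=\big(\omega_\alpha\beta_\alpha(p)+o(1)\big)p^{-s_\alpha}+\sum_{q\in S}\sum_i\kappa_{q,i}V_{q,i,\alpha}.
\end{equation}

\smallskip
\emph{Step 4: the rank.} We claim that the vectors $(D_pY_\alpha)_\alpha$ for $p\notin S$, together with the $V_{q,i}$, span $\HH^{nN}$. If not, they are all annihilated by a nonzero linear form $(c_\alpha)$ over $\HH$. By \eqref{Dp},
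\begin{equation}\label{linrel}
\sum_\alpha c_\alpha p^{-s_\alpha}\big(\omega_\alpha\beta_\alpha(p)+o(1)\big)=0\qquad\text{for all }p\notin S.
\end{equation}
For $c_\alpha\ne0$, the valuation of $c_\alpha p^{-s_\alpha}$ is $v(c_\alpha)+\sigma_\alpha\log p$. The difference of two such expressions is either constant or strictly monotone in $p$. So for all large $p$, the minimum is attained on one fixed set $A$ of indices, and both $v(c_\alpha)$ and $\sigma_\alpha$ are constant on $A$.

Fix $\alpha_0\in A$. For $\alpha\in A$, the difference $s_\alpha-s_{\alpha_0}$ is finite by (a); let $w_\alpha$ be its standard part. Divide \eqref{linrel} by $c_{\alpha_0}p^{-s_{\alpha_0}}$ and pass to the residue field. By \eqref{stpart}, there are $\gamma_\alpha\in\CC^\times$ such that
\[
\sum_{\alpha\in A}\gamma_\alpha\, a_{L_\alpha}(p)(\log p)^{k_\alpha+1}p^{-w_\alpha}=0\qquad\text{for all large }p .
\]
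Two indices in $A$ with the same $L_\alpha$ and $w_\alpha$ belong to the same block, so they have different $k_\alpha$. This contradicts Lemma \ref{primes} and proves the claim.

Thus the $D_p$ restrict to at least $nN-r|S|$ linearly independent $E$-derivations from $E(Y_\alpha)$ to $\HH$. Hence $\td_EE(Y_\alpha)\ge nN-r|S|$.
\end{proof}

\section{Algebraic arguments}\label{alg_sec}

We first give two consequences of Theorem \ref{alw}, in which $\zeta$ is applied coordinatewise. The first is the counterpart for $\zeta$ of \cite[Theorem 1.1]{EPZ}.

\begin{cor}
Let $X\subseteq\CC^n$ be an irreducible variety contained in no hyperplane $s_j=1$. The Zariski closure of $\zeta(X)$ has the same dimension as $X$ if and only if $X$ is defined by equations of the forms $s_i=c$ and $s_i=s_j$.
\end{cor}

\begin{proof}
Such varieties clearly have this property. Conversely, assume that the dimensions agree. Call two nonconstant coordinate functions on $X$ equivalent if they are equal or have sum $1$, and let $f_1,\dots,f_m$ represent the classes. The constant coordinates and these coincidences define an affine subspace of dimension $m$ containing $X$. By Theorem \ref{alw}, the $\zeta(f_j)$ are algebraically independent, so $m\le\dim X$ and $X$ is this subspace.

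If some $1-f_j$ were also a coordinate, then $\zeta(f_j)/\zeta(1-f_j)$ would be a nonconstant element of $\K_X$. By Theorem \ref{alw}, the closure of $\zeta(X)$ would have dimension at least $m+1$, which it does not.
\end{proof}

\begin{cor}
Let $W\subseteq\CC^n$ be a variety. Assume that $W$ contains no line on which the nonconstant coordinates are all equal and the constant coordinates are real numbers greater than $1$. Then, for every $\epsilon>0$, the number of rational points $x\in(1,\infty)^n$ of height at most $H$ with $\zeta(x)\in W$ is $O_\epsilon(H^\epsilon)$.
\end{cor}

\begin{proof}
The set $\{x\in(1,\infty)^n:\zeta(x)\in W\}$ is definable in an o-minimal structure \cite{DS}. By \cite{PW}, it suffices to show that it contains no semialgebraic arc. An analytic piece of such an arc lies on an irreducible curve $X$ with $\zeta(X)\subseteq W$, and no two coordinates on $X$ have sum $1$. By Theorem \ref{alw}, the images under $\zeta$ of the distinct nonconstant coordinates are algebraically independent. So $W$ contains a line of the excluded kind.
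\end{proof}

For example, this bounds the number of rational solutions of $\zeta(x)+\zeta(y)=\zeta(z)$ with $x,y,z>1$.

\begin{proof}[Proof of Theorem \ref{alw}]
Necessity follows from (L2). Assume that the pairs are unrelated, put $y_{j,k}:=L_j^{(k)}(f_j)$, and suppose that $P(y_{j,k})=0$ for a nonzero polynomial $P$ over $\K_X$. After clearing denominators, the coefficients of $P$ lie in the ring $R$ generated by $\CC(X)$ and the functions $e^g$ and $\Gamma^{(k)}(g)$, where $k\ge0$ and $g$ ranges over a finite set $\mathcal T$.

Choose a smooth point of $X$ at which all the functions involved are holomorphic, some coefficient of $P$ is nonzero, each $df_j$ is nonzero, and none of the nonzero functions $f_i-f_j$ and $f_i+f_j-1$ vanishes. Restrict to an irreducible curve through this point with a general tangent direction. The hypotheses and the nontrivial relation persist, so we may assume that $X$ is a smooth projective curve.

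Take $P$ of minimal total degree over $R$, and renumber so that some $y_{1,k}$ occurs in $P$. Let $k_0$ be the largest such $k$, and let $k_1$ be the largest order of any variable in $P$. By minimality, the function $\Sigma:=(\partial P/\partial y_{1,k_0})(y_{j,k})$ is nonzero. The ring $R$ is closed under $d/df_1$. Differentiating the relation $l\ge1$ times therefore gives
\begin{equation}\label{sep}
\Sigma\cdot y_{1,k_0+l}\in R\big[\,y_{1,k}\ (k<k_0+l),\ \ y_{j,k}\ (j>1,\ k\le k_1+l)\,\big].
\end{equation}

Let $x_0$ be a pole of $f_1$, let $1/z$ be a local coordinate at $x_0$, and let $I$ be the set of $j$ such that $f_j$ has a pole at $x_0$. Consider the countably many functions $g$ that lie in $\mathcal T$ or are integer combinations of the $f_j$. Each is either holomorphic at $x_0$ or asymptotic to $cz^d$ with $c\neq0$ and $d\ge1$. Choose $\theta\in\RR$ such that $\Re(ce^{id\theta})\ne0$ in all cases of the second kind.

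Now take a sequence tending to $x_0$ on the ray $\arg z=\theta$. We choose it to avoid the countably many zeros of $\Sigma$ and poles of the functions used in this proof, including the cotangents. At the resulting point $\xi$, each $g$ as above is either finite, or infinite with $\Im g=O(\Re g)$.

Let $E_0$ be a $\G$-field containing $z(\xi)$. It contains the values at $\xi$ of all elements of $\CC(X)$, and of the $y_{j,k}$ with $j\notin I$. If $g\in\mathcal T$ is finite at $\xi$, then $E_0$ also contains the values of $e^g$ and all $\Gamma^{(k)}(g)$. For each infinite $g\in\mathcal T$, we adjoin the values of $e^g$, $\Gamma(g)$, $\psi(g)$ and $\cot\pi g$. Since $\psi(g)=\psi(1-g)-\pi\cot\pi g$, the resulting field $E$ contains the values of all elements of $R$, whatever the sign of $\Re g$. It has finite rank.

Nonzero rational functions do not vanish at $\xi$, so the pairs $(L_j,f_j(\xi))$ with $j\in I$ are unrelated. They satisfy (a) and (b) of Theorem \ref{point}. Hence the $y_{j,k}(\xi)$ with $j\in I$ and $k\le N$ have transcendence degree at least $|I|N-C$ over $E$. But $1\in I$ and $\Sigma(\xi)\ne0$. So by \eqref{sep} and induction on $l$, this degree is at most $(|I|-1)N+O(1)$, which is a contradiction for large $N$.
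\end{proof}

\section{Holomorphic arguments}\label{hol_sec}

Theorem \ref{point} loses a constant, whereas \eqref{as} is sharp. The next lemma shows that the loss is harmless, because one failure of \eqref{as} produces a further relation in each higher order. Its proof uses the Lie derivative as in Ax \cite{Ax}.

\begin{lemma}\label{amplify}
If \eqref{as} fails for some $N=N_0$, then $\td_N\le(n-1)N+O(1)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is a ball. Let $\mathcal M$ be its field of meromorphic functions, and put $y_{j,k}:=L_j^{(k)}(f_j)$. In the space of K\"ahler differentials of $\mathcal M$ over $\CC$, let $W_N$ be the $\mathcal M$-span of the $df_j$ and the $dy_{j,k}$ with $k\le N$. Then $\dim W_N=\td_N$, and $W_N$ is also spanned by the $df_j$ and the elements
\[
\theta_{j,k}:=dy_{j,k}-y_{j,k+1}\,df_j,\qquad k\le N .
\]
The natural map to meromorphic $1$-forms on $Z$ kills every $\theta_{j,k}$ and sends $W_N$ onto a space of dimension $\rank(f)$. So the $\theta_{j,k}$ with $k\le N_0$ span a space of dimension at most $\td_{N_0}-\rank(f)<n(N_0+1)$. Hence they satisfy a nontrivial linear relation.

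Choose a constant vector field $\partial$ with $\partial f_j\neq0$ for all $j$. The Lie derivative $\mathcal L(a\,db):=(\partial a)\,db+a\,d(\partial b)$ satisfies $\mathcal L\theta_{j,k}=(\partial f_j)\theta_{j,k+1}$. Applying $\mathcal L$ to a relation therefore raises its top order by exactly one. So the $\theta_{j,k}$ with $k\le N$ satisfy at least $N-N_0$ independent relations, and $\td_N\le n+n(N+1)-(N-N_0)$.
\end{proof}

Functions whose values at a point of ${}^*Z$ are algebraically independent over $\CC$ are themselves algebraically independent. So if Theorem \ref{point} applies to the pairs $(L_j,f_j(\xi))$ for a single $\xi\in{}^*Z$, then $\td_N\ge nN-C$ for all $N$.

Moreover, an arbitrarily small perturbation of the sequence defining $\xi$ avoids any countably many proper analytic subsets of $Z$. We can thus always arrange that unrelated pairs stay unrelated at $\xi$ and that no pole is met, and we do so without further mention.

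\begin{proof}[Proof of Theorem \ref{asthm}(2)]
Let $\xi$ be defined by the given sequence, and let $E$ be a $\G$-field containing the $f_j(\xi)$. Their imaginary parts are finite, so (a) and (b) of Theorem \ref{point} hold. Hence $\td_N\ge nN-C$ for all $N$, and Lemma \ref{amplify} gives \eqref{as}.
\end{proof}

\section{Two arguments}\label{two_sec}

Theorem \ref{asthm}(1) has the following consequence in any number of variables.

\begin{cor}
Let $V\subseteq\CC^{n(N+2)}$ be a variety of codimension at least $2$, and let $H\subseteq(\CC\setminus\{1\})^n$ be a connected complex submanifold of codimension $1$, not necessarily closed. If
\[
\big(s_j,\zeta(s_j),\dots,\zeta^{(N)}(s_j)\big)_{1\le j\le n}\in V\qquad\text{for all }s\in H,
\]
then $H$ lies in a hyperplane $s_i=c$, $s_i=s_j$ or $s_i+s_j=1$.
\end{cor}

\begin{proof}
Assume that no $s_i$ is constant on $H$. After shrinking $H$ and renumbering, $s_2,\dots,s_n$ are coordinates on $H$ and $\partial s_1/\partial s_2\ne0$. By Theorem \ref{alw}, the $(n-2)(N+2)$ functions $s_j$ and $\zeta^{(k)}(s_j)$ with $j\ge3$ and $k\le N$ are algebraically independent. So the corresponding functions with $j\le2$ have transcendence degree at most $2(N+1)$ over them. The finitely many polynomial relations expressing this stay nontrivial when we fix general values of $s_3,\dots,s_n$. By Theorem \ref{asthm}(1), the function $(s_1-s_2)(s_1+s_2-1)$ vanishes on a general slice, hence on $H$.
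\end{proof}

For the rest of this section, we assume for a contradiction that $n=2$, that the pairs are unrelated, and that \eqref{as} fails. We write $\Lambda_j:=\Lambda_{L_j}$. By Lemma \ref{amplify},
\begin{equation}\label{small}
\td_N\le N+O(1).
\end{equation}
Our aim is to find a point of ${}^*Z$ which shows that $\td_N\ge2N-O(1)$.

\subsection{Passing to a closed curve}

The bound \eqref{small} persists on a holomorphic disc in $Z$, which we choose so that $f_1$ and $f_2$ stay nonconstant and the pairs stay unrelated. By \eqref{small}, some nonzero polynomial $F(s,t)$ in the functions $\Lambda_1^{(k)}(s)$ and $\Lambda_2^{(k)}(t)$ vanishes for $(s,t)=(f_1,f_2)$. By Theorem \ref{alw} with $X=\CC^2$, the meromorphic function $F$ is not identically zero on $\CC^2$.

The image of the disc therefore lies in an irreducible closed analytic curve in $\CC^2$. We replace $Z$ by the normalization of this curve, and $(f_1,f_2)$ by its coordinate functions $(s,t)$. All algebraic relations persist by the identity theorem. So \eqref{small} still holds, $F(s,t)=0$ on $Z$, and now the map $(s,t):Z\to\CC^2$ is \emph{proper}.

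The functions $\Re s$ and $\Re t$ are not both bounded above. Otherwise, for large real $a$, the harmonic function $\log|s-a|+\log|t-a|$ would tend to $+\infty$ outside compact sets and attain a minimum, which is impossible. By symmetry, we assume that $\Re s$ is unbounded above. A \textbf{tract} is a connected component of $\{\Re s>d\}\subseteq Z$, for some $d\ge1$.

\begin{lemma}\label{bounded}
There are $\lambda\in\QQ$ and a tract on which $\Re(t-\lambda s)$ is bounded.
\end{lemma}

\begin{proof}
Suppose not. We first find $\xi\in{}^*Z$ at which $\Re s$ is positive and infinite and $\Re(t-\lambda s)$ is infinite for every $\lambda\in\QQ$.

Start with points $P_\nu$ such that $d_\nu:=\Re s(P_\nu)\to\infty$. If they do not already give such a $\xi$, then there is a $\lambda$ with $|\Re(t-\lambda s)|<\sqrt{d_\nu}$ at $P_\nu$, for all $\nu$ in a set of the ultrafilter. The function $\Re(t-\lambda s)$ is unbounded on the component of $\{\Re s>d_\nu-1\}$ containing $P_\nu$. So we can move $P_\nu$ within this component to a point where $|\Re(t-\lambda s)|=\sqrt{d_\nu}$. At the new $\xi$, the element $\Re(t-\lambda s)$ is infinite and is $o(\Re s)$. Hence $\Re(t-\lambda's)$ is infinite for all $\lambda'\in\QQ$.

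At $\xi$, no nontrivial integer combination of $s$ and $t$ has finite real part, so (a) of Theorem \ref{point} holds for any $E$. If $\Re t>0$, we take $E:=\CC$. If $\Re t<0$, we take the field generated by the values $h(1-t)$ with $h\in\St$, which has finite rank by Lemma \ref{gfield}(2). In both cases we get $\td_N\ge2N-C$, contradicting \eqref{small}.
\end{proof}

We fix such a $\lambda$ and such a tract $\Omega$, a component of $\{\Re s>d\}$, and we set
\[
(L_*,t_*):=\begin{cases}(L_2,\,t)&\text{if }\lambda\ge0,\\(\widetilde L_2,\,1-t)&\text{if }\lambda<0,\end{cases}
\qquad\qquad w:=t_*-|\lambda|s .
\]
Then $\Re w$ is bounded on $\Omega$, and $(s,w):Z\to\CC^2$ is proper.

\subsection{Following a tract to infinity}

\begin{lemma}\label{sector}
There is a connected open set $U\subseteq\Omega$ on which $s$ is unbounded, $\Re s>2$, $|\arg s|<\frac\pi4$ and $w=O(\log|s|)$.
\end{lemma}

\begin{proof}
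First, $\Re(s^2)$ is unbounded above on $\Omega$. Otherwise $s$ omits a disc around some real $a>d$. Then
\[
u:=\log\left|\frac{s+a-2d}{s-a}\right|
\]
is harmonic, positive and bounded on $\Omega$, and it vanishes on $\partial\Omega$. Choose $w_1\in\RR$ with $|w-w_1|\ge1$ on $\Omega$. The harmonic function $u_1:=\log|s|+\log|w-w_1|$ is nonnegative on $\overline\Omega$ and tends to $+\infty$ outside compact subsets of $\overline\Omega$. The maximum principle gives $u\le\delta u_1$ for every $\delta>0$, which is absurd.

Put $K:=2(d+1)^2$, and choose $P\in\Omega$ with $\Re(s^2)>2K$. Choose $\epsilon>0$ so small that $|\epsilon\Re w|\le1$ on $\Omega$ and $\Re\cos(\epsilon w)<2$ at $P$. The harmonic function
\[
h:=\Re(s^2)-K\,\Re\cos(\epsilon w)
\]
is positive at $P$. Let $U$ be the component of $\Omega\cap\{h>0\}$ containing $P$. Since $\cos1>\frac12$, we have
\[
\Re(s^2)>(d+1)^2\cosh(\epsilon\Im w)\qquad\text{on }U .
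\]
This gives $\Re s>d+1$, $|\arg s|<\frac\pi4$ and $w=O(\log|s|)$ on $U$. In particular $\overline U\subseteq\Omega$, so $h=0$ on $\partial U$. By the maximum principle, $\overline U$ is not compact. By properness and the bound on $w$, the function $s$ is unbounded on $U$.
\end{proof}

\begin{lemma}\label{nodrift}
The function $w$ is bounded on $U$.
\end{lemma}

\begin{proof}
Suppose not. As $U$ is connected, $\Im w$ then takes all sufficiently large values of one sign on $U$. By Lemma \ref{sector}, $\Re s\ge e^{c|w|}$ on $U$ for some $c>0$ and all large $|w|$.

\smallskip
\emph{Case 1: $\lambda=0$, so $w=t$.} By (L1), after multiplying $F$ by an entire function of $t$, we can write $F=\sum_\nu B_\nu(t)D_\nu(s)$. Here the sum is finite, the $B_\nu$ are entire of order less than some $\rho$, and the $D_\nu$ are Dirichlet series converging absolutely for $\Re s>1$. Thus $F=\sum_mA_m(t)m^{-s}$, with each $A_m$ in the span of the $B_\nu$. Let $m$ be least with $A_m\ne0$. Since $F=0$ on $Z$, we have
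\[
|A_m(t)|=O\Big(e^{|t|^\rho}\big(\tfrac m{m+1}\big)^{\Re s}\Big)\qquad\text{on }U.
\]
So $|A_m(t)|<e^{-|t|^\rho}$ at all points of $U$ with $|t|$ large, and $|t|$ takes every large value on $U$. But Hadamard's minimum modulus theorem \cite[\S8.711]{Tit} gives arbitrarily large circles on which $|A_m(t)|>e^{-|t|^\rho}$. This is a contradiction.

\smallskip
\emph{Case 2: $\lambda\neq0$.} We claim that on $Z$ there is a relation
\begin{equation}\label{Srel}
\sum_\nu h_\nu(t_*)D_\nu(s,t_*)=0,
\end{equation}
where the $h_\nu\in\St$ are not all zero and the $D_\nu$ are distinct monomials in the functions $\Lambda_1^{(k)}(s)$ and $\Lambda_{L_*}^{(k)}(t_*)$. For $\lambda>0$, the relation $F=0$ has this form. For $\lambda<0$, consider the $2N-2$ functions
\[
\Lambda_1^{(k)}(s),\qquad \Lambda_{L_*}^{(k)}(t_*)-\Psi_{L_2}^{(k)}(t_*),\qquad 1\le k<N .
\]
By \eqref{fe}, they lie in a field of transcendence degree at most $\td_N+O(1)$. By \eqref{small}, they are algebraically dependent over $\CC$ for large $N$. Expanding such a dependence gives \eqref{Srel}, since its terms of top degree keep their constant coefficients.

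Expanding the $D_\nu$ as double Dirichlet series turns \eqref{Srel} into
\[
\sum_{m,l}h_{m,l}(t_*)\,\big(ml^{|\lambda|}\big)^{-s}\,l^{-w}=0,\qquad h_{m,l}\in\St,
\]
valid on $U$ for large $|s|$. The $h_{m,l}$ are not all zero, because the $D_\nu$ are linearly independent on $\CC^2$ by Theorem \ref{alw}. Let $\kappa$ be the least value of $ml^{|\lambda|}$ with $h_{m,l}\ne0$. It is attained by finitely many pairs $(m,l)$, and these have distinct $l$. The $h_\nu(t_*)$ and $\Re w$ are bounded for large $|s|$. So by absolute convergence, there is $\delta>0$ such that
\[
\sum_{ml^{|\lambda|}=\kappa}h_{m,l}(t_*)\,l^{-w}=O(e^{-\delta\Re s}).
\]

On $U$, the quantities $|t_*|$ and $\Re s$ are comparable for large $|s|$. Apply Lemma \ref{gfield}(2) to the nonzero $h_{m,l}$ in this sum, and multiply by $t_*^{e}$, where $e$ is the least exponent that occurs. We obtain a nonzero finite sum $A(w)=\sum_lc_l\,l^{-w}$, with constant coefficients, that tends to $0$ as $w\to\infty$ on $U$.

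Choose real numbers $y_\nu\to\pm\infty$, with the sign for which $\Im w$ takes all large values, such that the finitely many sequences $l^{-iy_\nu}$ converge. Then $A(\,\cdot+iy_\nu)$ converges locally uniformly to a nonzero entire function $A^*$. For each $y\in[0,1]$ and each large $\nu$, there is a point of $U$ with $\Im w=y_\nu+y$. Since $\Re w$ is bounded, it follows that $A^*$ has a zero with imaginary part $y$. So $A^*$ has uncountably many zeros, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asthm}(1)]
By Lemmas \ref{sector} and \ref{nodrift}, there is $\xi\in{}^*U$ at which $s$ is infinite, $|\arg s|\le\frac\pi4$, and $w$ is finite. We choose the sequence so that its values of $t$ are pairwise distinct; then $t(\xi)\notin\CC$. Let $E$ be a $\G$-field containing $s(\xi)$ and $t(\xi)$. Below, all functions are evaluated at $\xi$.

If $\lambda\ne0$, then $t_*=|\lambda|s+w$ has positive infinite real part, and $\Im t_*=O(\Re t_*)$. An integer combination of $s$ and $t$ with finite real part is a rational multiple of $t-\lambda s$, so it is finite. Theorem \ref{point} thus applies to $(L_1,s)$ and $(L_2,t)$, and it gives $\td_N\ge2N-C$.

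If $\lambda=0$, then $t$ is finite, so $E$ contains all $L_2^{(k)}(t)$. No nonzero meromorphic function on $\CC$ vanishes at a finite point outside $\CC$. So by Theorem \ref{alw}, these values are algebraically independent over $\CC$. By Theorem \ref{point} for the single pair $(L_1,s)$, the $L_1^{(k)}(s)$ with $k\le N$ have transcendence degree at least $N-C$ over $E$. Again $\td_N\ge2N-C$.

In both cases this contradicts \eqref{small}.
\end{proof}

\end{document}
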